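\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\numberwithin{equation}{section}

\begin{document}
\title{Perfect matchings in non-bipartite hyperfinite graphings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a hyperfinite one-ended graphing has a measurable perfect matching if it has an everywhere positive measurable perfect fractional matching that satisfies Edmonds' blossom inequalities and is strict at infinity. This extends a theorem of Bowen, Kun and Sabok beyond bipartite graphs. An example shows that strictness cannot be omitted. For locally finite hyperfinite graphings with any number of ends, we show under the same hypothesis that parity is the only obstruction. As an application, we determine which Cayley graphs have a factor of iid perfect matching, completing the answer to a question of Lyons and Nazarov.
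\end{abstract}
\maketitle

\section{Introduction}

A basic problem of measurable combinatorics is to decide when a graphing, i.e., a measure preserving Borel graph on a probability space, has a measurable perfect matching. One needs at least a measurable \emph{perfect fractional matching}, a function $\tau:E\to[0,1]$ whose values sum to $1$ at each vertex. This is not enough, as shown by the $2$-regular example of Laczkovich \cite{Lac} and the regular treeings of Kun \cite{Kun}. Bowen, Kun and Sabok \cite[Theorem 1.1]{BKS} proved that it is enough if the graphing is hyperfinite, one-ended and \emph{bipartite}, and $\tau$ is everywhere positive.

In this paper we allow odd cycles. A \emph{blossom} is a finite set $S$ of at least three vertices such that, for every $v\in S$, the graph induced on $S\setminus\{v\}$ has a perfect matching. Write $\partial S$ for the set of edges leaving $S$, and $\tau(\partial S)$ for the sum of $\tau$ over this set. Blossoms have odd size, so every average of perfect matchings satisfies Edmonds' \emph{blossom inequalities}
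\begin{equation}\label{blossom}
\tau(\partial S)\ge 1\quad\text{for every blossom } S.
\end{equation}
We say that $\tau$ is \emph{strict at infinity} if for a.e.\ vertex $v$ there is $\eta>0$ such that only finitely many blossoms containing $v$ have $\tau(\partial S)<1+\eta$. Our main result is the following.

\begin{theorem}\label{main}
Let $G$ be a hyperfinite one-ended graphing. Suppose that $G$ has an everywhere positive measurable perfect fractional matching $\tau$ that satisfies \eqref{blossom} and is strict at infinity. Then $G$ has a measurable perfect matching. Moreover, $\tau$ lies in the $L^2$-closed convex hull of the measurable perfect matchings.
\end{theorem}

A bipartite graph has no blossoms, so in that case both additional conditions are vacuous and the statement is that of \cite{BKS}. The finite theory suggests that \eqref{blossom} alone should suffice in general. It does not.

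\begin{theorem}\label{example}
There is a hyperfinite one-ended graphing of maximum degree $3$ that has no measurable perfect matching, but has a measurable perfect fractional matching with values in $\{\frac14,\frac12\}$ satisfying \eqref{blossom}.
\end{theorem}

We also treat two-ended graphings, to which \cite[Corollary 3.5]{BKS} reduces the bipartite problem. An \emph{odd subgraph} is a spanning subgraph in which every degree is odd.

\begin{theorem}\label{parity}
Let $G$ be a locally finite hyperfinite graphing with an everywhere positive measurable perfect fractional matching that satisfies \eqref{blossom} and is strict at infinity. Then $G$ has a measurable perfect matching if and only if it has a measurable odd subgraph.
\end{theorem}

This gives a characterization already in the bipartite case: a locally finite hyperfinite bipartite graphing has a measurable perfect matching if and only if it has a measurable perfect fractional matching $x$ such that $\{x>0\}$ contains a measurable odd subgraph. Taking $\tau=1/d$ in Theorems \ref{main} and \ref{parity}, we obtain a common extension of \cite[Corollary 1.2 and Theorem 1.3]{BKS}.

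\begin{cor}\label{regular}
Let $G$ be a $d$-regular hyperfinite graphing in which every blossom has at least $d$ boundary edges, and every vertex lies in only finitely many blossoms with exactly $d$ boundary edges. If $G$ is one-ended or $d$ is odd, then $G$ has a measurable perfect matching.
\end{cor}

Lyons and Nazarov \cite{LN} asked which Cayley graphs have a factor of iid perfect matching, and constructed one in the bipartite non-amenable case. Cs\'oka and Lippner \cite{CL} settled all non-amenable Cayley graphs, Weilacher \cite{Wei} treated abelian groups, and Bowen, Kun and Sabok \cite[Theorem 1.4]{BKS} settled all bipartite Cayley graphs. We handle the remaining case, that of non-bipartite Cayley graphs of amenable groups.

\begin{theorem}\label{fiid}
Let $\Gamma$ be an infinite finitely generated group.
\begin{itemize}
\item If $\Gamma\cong\ZZ\ltimes\Delta$ for a finite normal subgroup $\Delta$ of odd order, then no Cayley graph of $\Gamma$ has a factor of iid perfect matching.
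\item Otherwise, every Cayley graph of $\Gamma$ has a factor of iid perfect matching.
\end{itemize}
\end{theorem}

In particular, every one-ended Cayley graph has one, which answers \cite[Question 1.5]{BKS}.

The results of \cite{BKS} have been extended in other directions. Bowen, Poulin and Zomback \cite{BPZ} found Baire measurable perfect matchings in one-ended regular graphs. Bowen, Conley and Weilacher \cite{BCW} removed the invariance of the measure from the odd degree theorem, and Murray \cite{Mur} obtained edge colorings for many two-ended groups. These results concern bipartite graphs. Kastner and Lyons \cite{KL} allow odd cycles, but work with Baire category and non-amenable graphs.

Our proof compares two independent random perfect matchings with the same, suitably generic, marginals. If they differ along bi-infinite paths, we close long pieces of these paths by alternating paths in many different ways, and average the resulting switchings. The small errors in the degrees are absorbed by odd cycles. The ideas of covering lines by many families of cycles that rarely overlap elsewhere, and of making room by mixing with $\tau$, come from \cite[Sections 5--7]{BKS}. Shrinking blossoms and growing a graph by alternating ears are classical, see \cite{LP}. When shrinking leaves a one-ended bipartite graphing, we use the theorem of \cite{BKS} and do not reprove it.

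\subsection{Future work}
We consider only perfect matchings, not the $f$-matchings of \cite[Theorem 3.3]{BKS}. Call a blossom \emph{tight} if equality holds in \eqref{blossom}. Two questions about tight blossoms remain open here.

\begin{question}
Does Theorem \ref{main} hold if strictness at infinity is weakened to the assumption that each vertex lies in finitely many tight blossoms?
\end{question}

\begin{question}
Does every bridgeless $3$-regular hyperfinite graphing have a measurable perfect matching?
\end{question}

\subsection{Organization}
Section \ref{sec:basics} fixes notation. In Section \ref{sec:tight} we prove Theorem \ref{example} and remove tight blossoms. Sections \ref{sec:polytope} and \ref{sec:circuits} develop the analytic and combinatorial tools, which are combined in Section \ref{sec:switch} to prove Theorem \ref{main}. Theorems \ref{parity} and \ref{fiid} are proved in Sections \ref{sec:two} and \ref{sec:fiid}.

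\section{Notation and basics}\label{sec:basics}

As in \cite{BKS}, a \emph{graphing} $G=(V,E)$ is a locally countable Borel graph on a standard probability space $(V,\nu)$ whose connectedness relation preserves $\nu$. It is \emph{hyperfinite} if this relation is a.e.\ an increasing union of Borel equivalence relations with finite classes. We discard invariant null sets without comment. Norms refer to the edge measure $\mu(F)=\frac12\int\deg_F\,d\nu$.

We identify sets of edges with their indicator functions, and write $E(K)$ for the set of edges inside $K$ and $\partial v$ for $\partial\{v\}$. Let $\cK$ be a Borel family of disjoint finite sets, each contained in a component. We integrate over $\cK$ using $\nu$ on a Borel transversal, so that $\int_\cK\sum_{e\in E(K)}h(e)=\int_{\bigcup_K E(K)}h\,d\mu$.

A connected graph has $n$ \emph{ends} if $n$ is the largest number of components containing a ray that can remain after deleting finitely many vertices. A \emph{line} of a subgraph is a component that is a bi-infinite path. We use three standard facts.
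\begin{itemize}
\item[(F1)] If we select, in a Borel way, finite nonempty subsets of some classes of a Borel subequivalence relation of the connectedness relation, then almost all of those classes are finite. In particular, a Borel set that meets a line of a Borel subgraph meets it infinitely often in both directions.
\item[(F2)] Almost every component of a hyperfinite graphing has at most two ends \cite{Ada}, \cite[Lemma 3.23]{JKL}.
\item[(F3)] A Borel family of finite subsets of components has a Borel maximal disjoint subfamily \cite[Lemma 7.3]{KM}.
\end{itemize}

\begin{theorem}[Edmonds \cite{Edm}, Pulleyblank--Edmonds \cite{PE}]\label{edmonds}
A nonnegative function $x$ on the edges of a finite graph is a convex combination of matchings if and only if $x(\partial v)\le1$ for every vertex $v$ and $x(E(S))\le(|S|-1)/2$ for every blossom $S$.
\end{theorem}

Let $Q=Q(G)$ be the set of measurable perfect fractional matchings satisfying \eqref{blossom}. If all vertex sums are $1$, then $2x(E(S))=|S|-x(\partial S)$. So the two forms of the blossom inequalities agree for such $x$.

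A \emph{random configuration} on $G$ is a Borel assignment $v\mapsto P_v$, constant on components, where $P_v$ is a probability measure on configurations $\omega$ on the component of $v$. The pairs $(v,\omega)$ form a graphing with measure $\int P_v\,d\nu$, in which $(u,\omega)$ and $(v,\omega)$ are adjacent when $uv\in E$. We call it the \emph{extension} of $G$ by $\omega$. Its components are copies of those of $G$, and it is hyperfinite if $G$ is. Expectations and independence always refer to $P_v$, with the component fixed.

\begin{lemma}\label{random}
If $G$ is hyperfinite and $x\in Q$, then there is a random perfect matching $M$ with $\EE M=x$.
\end{lemma}

\begin{proof}
We use weak compactness as in \cite[Lemma 2.3]{BKS}. Exhaust the connectedness relation by finite relations. In each class $K$ of the $n$-th relation, Theorem \ref{edmonds} gives a random matching with marginals $x|_{E(K)}$. Choose its law in a Borel way, and sample different classes independently. For a finite set $F$ of edges in a component and $A\subseteq F$, let $p_n(F,A)$ be the probability that the resulting matching meets $F$ in $A$.

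By Mazur's lemma, some convex combinations of the tails of $(p_n)$ converge for all $(F,A)$ in almost every component. The limits are consistent, so they define a random matching with marginals $x$. Each vertex $v$ is covered with probability $x(\partial v)=1$.
\end{proof}

\section{Tight blossoms}\label{sec:tight}

We first show that nested tight blossoms can make a one-ended graphing as rigid as a line.

\begin{proof}[Proof of Theorem \ref{example}]
Let $T$ be an irrational rotation and $L$ the graphing joining $p$ to $Tp$. It has no measurable perfect matching, since the set of $p$ matched to $Tp$ would be $T^2$-invariant and of measure $\frac12$. Write $p+i$ for $T^ip$.

Choose sets $F_0\supseteq F_1\supseteq\cdots$ of positive measure as follows. The triples $\{p,p+1,p+2\}$ with $p\in F_0$ are disjoint, and at least two points of $F_n$ lie between any two consecutive points of $F_{n+1}$. For each such consecutive pair, let $p$ and $q$ be the first and last points of $F_n$ strictly between them. Form the interval $I=[p,b]$, where $b\in\{q+1,q+2\}$ is chosen to make $|I|$ even. Call $p,p+1,b-1,b$ its \emph{corners}.

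These intervals avoid the triples of $F_{n+1}$. So any two intervals are disjoint, or one lies inside the other and avoids its corners. If $F_{n+1}$ has small enough measure, the intervals of step $n$ cover all but $2^{-n}$ of the space. Then a.e.\ orbit is an increasing union of intervals.

Let $G$ be $L$ together with the chords $\{p,b-1\}$ and $\{p+1,b\}$ of every interval. It is hyperfinite and has maximum degree $3$. Deleting an interval leaves two rays, which are joined by a chord of a larger interval. Hence $G$ is one-ended.

Choose one of the two perfect matchings of each orbit of $L$ at random. For each interval, it contains both or neither of $\{p,p+1\}$ and $\{b-1,b\}$. In the first case, replace these edges by the two chords with probability $\frac12$. The marginals of this random perfect matching are $\frac14$ and $\frac12$, and they satisfy \eqref{blossom}.

Finally, let $M$ be a perfect matching of $G$. The boundary of $I=[p,b]$ consists of two edges of $L$, and $M$ contains both or neither because $|I|$ is even. If it contains both, it uses neither chord of $I$. If it contains neither, then $p$ and $b$ are matched with $p+1$ and $b-1$ in some order. Thus $M$ uses both chords or neither. Replacing each used pair by $\{p,p+1\}$ and $\{b-1,b\}$ gives a perfect matching of $L$, so $M$ is not measurable.
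\end{proof}

If each vertex lies in only finitely many tight blossoms, we can shrink them. For $\tau\in Q$ put
\[
s(v)=\inf\{\tau(\partial S)-1: S\text{ is a blossom containing }v\},
\]
where $\inf\emptyset=\infty$.

\begin{lemma}\label{shrink}
It suffices to prove Theorems \ref{main} and \ref{parity} when $s(v)>0$ for a.e.\ $v$.
\end{lemma}

\begin{proof}
Consider a Borel partition of $V$ into singletons and tight blossoms. Contract its parts, and merge parallel edges by adding their weights. We obtain a hyperfinite graphing $\bar G$, on a transversal with normalized measure, and a positive perfect fractional matching $\bar\tau$. The parts are finite and connected, so the number of ends is unchanged.

Deleting any one vertex from a part leaves a graph with a perfect matching. Hence measurable perfect matchings of $\bar G$ lift to $G$. For the same reason, the union of the parts in a blossom of $\bar G$ is a blossom of $G$, with the same boundary weight. So $\bar\tau$ satisfies \eqref{blossom} and is strict at infinity.

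Start with singletons. At each step use (F3) to contract a maximal disjoint family of tight blossoms of the current quotient. Each vertex lies in finitely many tight blossoms of $G$, so its part eventually stabilizes. The limit quotient $\bar G$ has no tight blossom, since one would contradict maximality once its parts had stabilized. Strictness at infinity now gives $s>0$ on $\bar G$.

If $G$ is locally finite and $J$ is an odd subgraph, then the pairs of parts joined by an odd number of edges of $J$ form an odd subgraph of $\bar G$. This completes the reduction for Theorem \ref{parity}.

It remains to transfer the last assertion of Theorem \ref{main}. Let $N$ be a random perfect matching with marginals $\tau$. For each part $B$, it has exactly one edge in $\partial B$, since the number of such edges is odd and has mean $1$. Lift a measurable perfect matching of $\bar G$ at random as follows. Represent each of its edges $BB'$ by an edge $e$ of $G$ with probability $\tau(e)/\bar\tau(BB')$. Then fill $B$ according to the law of $N\cap E(B)$ given $e\in N$.

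Using one uniform random number for all the edges and another for all the parts makes every outcome measurable. The mean of the lift therefore lies in the closed convex hull of the measurable perfect matchings of $G$. This mean is given by an affine map that sends $\bar\tau$ to $\tau$. By Scheff\'e's lemma at each part, the map preserves a.e.\ convergence of perfect fractional matchings to $\bar\tau$. By Scheff\'e's lemma again, a.e.\ convergence of perfect fractional matchings to $\tau$ implies convergence in $L^1$, and hence in $L^2$.
\end{proof}

\section{The matching polytope}\label{sec:polytope}

In this section $G$ is a hyperfinite graphing with infinite components, and $\tau\in Q$ is everywhere positive. Call $x\in Q$ a \emph{continuity point} if every sequence in $Q$ that converges to $x$ weakly in $L^2$ also converges in norm.

\begin{lemma}\label{dense}
The continuity points are weakly dense in $Q$.
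\end{lemma}

\begin{proof}
Let $Q'$ be the set of measurable $x\ge0$ satisfying the inequalities of Theorem \ref{edmonds}. It is convex and norm closed, and $\|x\|_2^2\le\|x\|_1\le\frac12$ on it. So $Q'$ is weakly compact and metrizable. Both norms are weakly lower semicontinuous on $Q'$. Hence $Q=\{x\in Q':\|x\|_1=\frac12\}$ is a $G_\delta$ subset, and is Polish. By the Baire category theorem, $\|\cdot\|_2$ is continuous at a dense set of points of $Q$. In a Hilbert space, weak convergence together with convergence of norms implies norm convergence.
\end{proof}

The next lemma says that a continuity point has no large local distortions of mean zero.

\begin{lemma}\label{spread}
Let $x$ be a continuity point and $\beta>0$. There is $\varepsilon>0$ with the following property. Let $\cK$ be a Borel family of disjoint finite sets of bounded size. For $K\in\cK$ let $u_K:E(K)\to[-1,1]$ be a random vector with boundedly many possible values, whose law is Borel in $K$. Suppose that
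\[
\EE u_K=0\quad\text{for all }K,\qquad \int_\cK\EE\sum_{e\in E(K)}u_K(e)^2\ge\beta.
\]
Then one can choose, in a Borel way, a possible value of each $u_K$ so that their sum $u$ satisfies $\operatorname{dist}_2(x+u,Q)>\varepsilon$.
\end{lemma}

\begin{proof}
There are unit vectors $g_1,\dots,g_r\in L^2$ and $0<\varepsilon<\sqrt\beta/2$ such that every $y\in Q$ with $\max_j|\langle y-x,g_j\rangle|\le2\varepsilon$ has $\|y-x\|_2<\sqrt\beta/4$.

The measure on $\cK$ is non-atomic, since the components are infinite. By the Dvoretzky--Wald--Wolfowitz form of Lyapunov's theorem \cite{DWW}, a random choice among finitely many options on a non-atomic space can be replaced by a measurable choice that preserves finitely many integrals. So we can choose the values with $\langle u,g_j\rangle=0$ for all $j$ and $\|u\|_2^2\ge\beta$. If $y\in Q$ and $\|y-x-u\|_2\le\frac32\varepsilon$, then $\|y-x\|_2>\sqrt\beta/4$, contradicting the choice of the $g_j$.
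\end{proof}

We next use odd cycles to correct small errors.

\begin{definition}
Let $Z\subseteq V$ and $0<\lambda\le1$. A function $y:E\to[0,1]$ is \emph{$(Z,\lambda)$-approximate} if
\begin{itemize}
\item[(a)] $y(\partial v)=1$ for $v\notin Z$, and $|y(\partial v)-1|\le\lambda$ for $v\in Z$;
\item[(b)] $y(\partial S)\ge1$ for blossoms disjoint from $Z$, and $y(\partial S)\ge1-\lambda$ for all blossoms.
\end{itemize}
\end{definition}

These conditions are preserved by averaging.

\begin{lemma}\label{absorb}
Suppose that $s>0$ and that no component of $G$ is bipartite. There are Borel sets $Z_1\subseteq Z_2\subseteq\cdots$ with union $V$ and the following property. For all $n$ and $\varepsilon>0$, if $\lambda$ is small enough, then every measurable $(Z_n,\lambda)$-approximate function is within $L^2$-distance $\varepsilon$ of $Q$.
\end{lemma}

\begin{proof}
Let $E_n$ consist of the edges $e$ with $\tau(e)\ge1/n$ whose two endpoints have $s\ge1/n$. Let $Z_n$ consist of the vertices on a closed walk of odd length at most $n$ in $E_n$. These sets increase to $V$.

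For $v\in Z_n$, choose such a walk starting at $v$ in a Borel way. Let $c_v$ be obtained by adding $\frac12,-\frac12,\dots,\frac12$ to its successive edges. The sum of $c_v$ is $1$ at $v$ and $0$ at every other vertex. Given a $(Z_n,\lambda)$-approximate $y$, put
\[
r=\sum_{v\in Z_n}(y(\partial v)-1)c_v,\qquad y'=(1-\delta)(y-r)+\delta\tau,
\]
where $0<\delta<1$ and $2\delta\le\varepsilon^2$. The graph $E_n$ has maximum degree at most $n$. Hence $r$ is supported on $E_n$, and $|r|\le C\lambda\tau$ for some $C=C(n)$. If $C\lambda\le\delta$, then $y'$ is a perfect fractional matching, and $\|y'-y\|_2^2\le\|y'-y\|_1\le2\delta$.

Let $S$ be a blossom. If $s<1/n$ throughout $S$, then $S$ misses $Z_n$ and $\partial S$ misses $E_n$, so $y'(\partial S)\ge1$. Otherwise $\tau(\partial S)\ge1+1/n$, and
\[
y'(\partial S)\ge(1-\delta)(1-\lambda)+(\delta-C\lambda)(1+1/n).
\]
The right side tends to $1+\delta/n$ as $\lambda\to0$. Thus $y'\in Q$ for all small $\lambda$.
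\end{proof}

\section{Covering lines with circuits}\label{sec:circuits}

In this section $G$ is a hyperfinite graphing with Borel perfect matchings $N,N_1,N_2,\ldots$ such that every edge belongs to infinitely many $N_j$. Later, these will be random matchings and $G$ will be an extension. Write $v^*$ for the vertex matched to $v$ by $N$.

\begin{lemma}\label{cells}
Let $R$ be a Borel set meeting every component. There is a Borel partition of $V$ into finite sets $B_r\ni r$, for $r\in R$, with the following property. If an edge joins $B_r$ to $B_{r'}$ and $r\ne r'$, then there is an $N$-alternating path from $r$ to $r'$ inside $B_r\cup B_r^*\cup B_{r'}\cup B_{r'}^*$.
\end{lemma}

\begin{proof}
Put $H_0=R\cup R^*$. Obtain $H_j$ from $H_{j-1}$ by adding the vertices of all components of $N\triangle N_j$ that meet $H_{j-1}$. Each $H_j$ is closed under $*$. An edge leaving $\bigcup_jH_j$ would lie in $N_j\setminus N$ for arbitrarily large $j$, which is impossible. So $\bigcup_jH_j=V$.

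We define a path $P(v)$ from each vertex $v$ to $R$. It is trivial if $v\in R$, and is the edge $vv^*$ if $v\in R^*\setminus R$. For $v\in H_j\setminus H_{j-1}$, follow the component of $N\triangle N_j$ from $v$, starting with $vv^*$, until the first vertex $w\in H_{j-1}$. Then continue with $P(w)$. The vertex $w$ exists by (F1), and it is reached by an edge outside $N$.

Thus $P(v)$ is a simple $N$-alternating path, and it starts with an edge of $N$ unless it is trivial. Its last vertex $\rho(v)$ is its only vertex in $R$. If it traverses an edge of $N$ from $w$ to $w^*$, then its part from $w$ onwards is $P(w)$. Put $B_r=\rho^{-1}(r)$. These sets are finite by (F1), and $P(v)\subseteq B_r\cup B_r^*$ for $v\in B_r$.

Choose adjacent $a\in B_r$ and $b\in B_{r'}$ minimizing the total length of $P(a)$ and $P(b)$. If $a=r$ and $b=r'$, the edge $ab$ is the required path. Assume this is not so.

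No minimizing pair is joined by an edge of $N$. Indeed, suppose that $ab\in N$ and, say, $a\notin R$. Then $P(a)$ starts with $a,b$, and it does not end at $b$ because $b\notin B_r$. Its third vertex is a neighbor of $b$ in $B_r$ with a shorter path, a contradiction.

If $P(a)$ and $P(b)$ met, they would share a vertex outside $R$, and hence an edge of $N$. They would traverse this edge in opposite directions, since $B_r\cap B_{r'}=\emptyset$. Its endpoints would then be another minimizing pair, which we have excluded. So the paths are disjoint, and joining them by $ab$ proves the lemma.
\end{proof}

\begin{definition}
Fix $Z\subseteq V$. An \emph{ear} is an $N$-alternating path of positive length with both endpoints in $Z$. A \emph{circuit} $C$ consists of a finite vertex-disjoint union $A_C$ of paths and cycles, together with a set of ears whose endpoints are exactly the vertices of degree one in $A_C$, each occurring once. The ears may meet $A_C$ elsewhere. A family of circuits is a \emph{$k$-system} if, counting with multiplicity,
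\begin{itemize}
\item every edge lies in at most $k$ of the sets $A_C$;
\item every vertex lies on at most two ears and is an endpoint of at most one.
\end{itemize}
\end{definition}

\begin{lemma}\label{circuits}
Let $Z\subseteq V$ be Borel, and let $D$ be a Borel subgraph with all degrees $0$ or $2$. Suppose that one of the following holds on a set of components of positive measure:
\begin{itemize}
\item[(i)] $D$ contains a finite cycle;
\item[(ii)] at least two lines of $D$ meet $Z$;
\item[(iii)] the component is one-ended, and exactly one line of $D$ meets $Z$.
\end{itemize}
Then there is $\alpha>0$ such that for every $k$, in the extension of $G$ by iid uniform vertex labels, there is a Borel $k$-system with all $A_C\subseteq D$ and
\[
\int\sum_C1_{A_C}\,d\mu\ge k\alpha .
\]
\end{lemma}

\begin{proof}
Restrict to the components in question. In case (i), take each finite cycle $k$ times, with no ears.

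In the other cases, let $R$ be the set of vertices of $Z$ on lines of $D$, and apply Lemma \ref{cells}. Call a pair $rr'$ a \emph{link} if an edge joins $B_r$ to $B_{r'}$. Choose for each link, in a Borel way, the ear provided by that lemma. Every vertex lies in at most two of the sets $B_r\cup B_r^*$. So the ears of any family of pairwise disjoint links satisfy the second condition in the definition of a $k$-system.

\smallskip
\textbf{Case (ii).} By connectedness, each component contains a link between different lines. The graph of these links is a countable union of Borel matchings, so it contains a Borel matching $\cE$ of positive measure. Let $\Lambda$ be the union of the lines meeting $\cE$, and put $b=\mu(\Lambda)>0$.

Use the labels to divide $\cE$ into $\cE_1,\dots,\cE_k$, assigning its links independently and uniformly. By (F1), each line of $\Lambda$ meets $\cE$ infinitely often, so it a.s.\ meets every $\cE_i$. The graph $W_i=\Lambda\cup\cE_i$ is a hyperfinite graphing of maximum degree $3$.

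Almost every edge of $\Lambda$ lies on a finite cycle of $W_i$. Otherwise, by (F1), a non-null set of lines would contain bridges of $W_i$ arbitrarily far in both directions. On such a line, take two bridges on opposite sides of an endpoint of a link in $\cE_i$. Deleting them leaves three infinite components: two contain the tails of the line, and the third contains the line at the other end of the link. This contradicts (F2).

By hyperfiniteness, there is a Borel partition into finite sets such that the edges of $\Lambda$ lying on a cycle of $W_i$ within a part have measure at least $b/2$. In each part, a uniformly random subgraph with even degrees contains each such edge with probability $\frac12$. Choose one containing at least half of them. It is a vertex-disjoint union of cycles. Replacing the links of these cycles by their ears gives circuits covering measure at least $b/4$. Taking all $i\le k$ gives a $k$-system with $\alpha=b/4$.

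\smallskip
\textbf{Case (iii).} Let $\Lambda$ be the union of the lines meeting $Z$, and put $b=\mu(\Lambda)$. Each link spans an interval of $\Lambda$.

Every edge $e$ of $\Lambda$ lies in such intervals of arbitrarily large length. Suppose that all those containing $e$ have length less than $l$. Delete the finitely many sets $B_r$ with $r$ within distance $l$ of $e$ along the line. No remaining edge joins a set $B_r$ with $r$ to the left of $e$ to one with $r$ to the right. Both tails of the line contain infinitely many points of $R$, so they are separated. This contradicts one-endedness.

Given $l$, choose $l'$ so that the intervals of links with lengths in $[l,l']$ cover measure at least $b/2$. Select a vertex-disjoint subfamily greedily in order of decreasing length, using (F3). Each of the original intervals lies in the threefold enlargement of a selected one. So the selected intervals cover measure at least $b/6$. Their endpoints have measure at most $2/l$.

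Do this successively for $l_1,\dots,l_k$, growing so fast that
\[
l_i'\sum_{j>i}2/l_j\le b/12\qquad\text{for all } i.
\]
Remove from the $i$-th family the intervals that share an endpoint with an interval of a later family. Each family still covers measure at least $b/12$, and all the remaining links are disjoint. The intervals, each with the ear of its link, form a $k$-system with $\alpha=b/12$.
\end{proof}

\section{Switching random perfect matchings}\label{sec:switch}

For a matching $M$ and a union $A$ of disjoint $M$-alternating paths and cycles, put $z_A^M=1_{A\setminus M}-1_{A\cap M}$. The sum of $z^M_A$ at a vertex is $\pm1$ if the vertex has degree one in $A$, and is $0$ otherwise.

\begin{lemma}\label{switch}
Let $M$ and $N$ be perfect matchings of a graph, and consider a $k$-system in which every $A_C$ is $M$-alternating. Let $k\ge3$, $t=1/(2k)$ and $\lambda=3/k$. Put
\[
X=M+t\sum_Cz^M_{A_C},\qquad X'=N+\frac13\sum_Pz_P^N,
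\]
where $P$ ranges over the ears. Then $y=(1-\lambda)X+\lambda X'$ is $(Z,\lambda)$-approximate.
\end{lemma}

\begin{proof}
Both $X$ and $X'$ take values in $[0,1]$. We have $X\ge\frac12$ on $M$, and $X'\ge\frac13$ on $N$ and on all edges of ears. The vertex sums of $y$ differ from $1$ only at endpoints of ears, and there by at most $t+\lambda/3\le\lambda$. This proves (a).

Let $S$ be a finite set of odd size, and let $m$ be the number of ears with exactly one endpoint in $S$. We claim that
\begin{equation}\label{cut}
X(\partial S)\ge1-tm.
\end{equation}
The number $|M\cap\partial S|$ is odd. If it is at least $3$, then $X(\partial S)\ge\frac32$. If it is $1$, then $z^M_{A_C}(\partial S)\ge-1$ for every $C$. Moreover, this integer has the same parity as the number of vertices of $S$ with degree one in $A_C$. So it is nonnegative unless some ear of $C$ has exactly one endpoint in $S$. This proves \eqref{cut}.

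If $S$ misses $Z$, then $m=0$, and the same argument applied to $N$ gives $X'(\partial S)\ge1$. Thus $y(\partial S)\ge1$. For general $S$, each of the $m$ ears has an edge in $\partial S$, and each edge lies on at most two ears. Hence $X'(\partial S)\ge m/6$. As $\lambda=6t$, we obtain
\[
y(\partial S)\ge(1-\lambda)(1-tm)+tm\ge1-\lambda.\qedhere
\]
\end{proof}

\begin{prop}\label{key}
Let $G$ be a hyperfinite graphing whose components are infinite and non-bipartite. Suppose that $\tau\in Q$ is everywhere positive and $s>0$. Let $x$ be a continuity point, and let $M,M'$ be independent copies of a random perfect matching with marginals $x$. Then a.s., in a.e.\ component, $M\triangle M'$ is empty or a single line. In one-ended components it is empty.
\end{prop}

\begin{proof}
Put $D=M\triangle M'$. Take random perfect matchings $N,N_1,N_2,\ldots$ with marginals $\tau$ and iid vertex labels, independent of each other and of $M,M'$. Since $\tau>0$, every edge a.s.\ belongs to infinitely many $N_j$.

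Suppose the conclusion fails. Then for some $n$, the graph $D$ and the set $Z=Z_n$ of Lemma \ref{absorb} satisfy one of the conditions of Lemma \ref{circuits}. We apply that lemma in the extension that records only $D,N,N_1,\ldots$ and the labels. Thus the circuits do not change when $M$ and $M'$ are interchanged.

Let $\alpha$ be the resulting constant, and take $\varepsilon$ from Lemma \ref{spread} for $\beta=(\alpha/8)^2$. Choose $k\ge3$ so large that $\lambda=3/k$ satisfies $\sqrt{2\lambda}\le\varepsilon/2$ and is small enough for Lemma \ref{absorb} with $\varepsilon/2$. Put $t=1/(2k)$ and fix a $k$-system from Lemma \ref{circuits}.

Circuits are finite and $G$ is hyperfinite. So there is a Borel partition $\cK$ of $V(G)$ into sets of bounded size such that the circuits lying, with their ears, inside one part contribute at least $k\alpha/2$ to the integral in Lemma \ref{circuits}. Discard the other circuits. Put
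\[
a=t\sum_C1_{A_C},\qquad U=a\cdot(M'-M)=t\sum_Cz^M_{A_C}.
\]
Then $\int\EE a\,d\mu\ge\alpha/4$. By the symmetry between $M$ and $M'$, we have $\EE U=0$ and $\EE(U\cdot M')=\frac12\EE a$ on every edge. For $K\in\cK$ define
\[
u_K=\EE\bigl[\,U|_{E(K)}\ \big|\ M'\cap E(K)\,\bigr].
\]
These random vectors have mean zero and boundedly many values, and
\[
\int_\cK\EE\sum_{e\in E(K)}u_K(e)M'(e)=\frac12\int\EE a\,d\mu\ge\frac\alpha8.
\]
Since $\int\EE M'\,d\mu=\frac12$, the Cauchy--Schwarz inequality gives $\int_\cK\EE\sum_eu_K(e)^2\ge\beta$.

Now make any Borel choice of a possible value $m_K$ of $M'\cap E(K)$ for each $K$. Let $u$ be the sum of the corresponding values of $u_K$. We show that $x+u$ is within $\varepsilon$ of $Q$, contradicting Lemma \ref{spread}.

Sample $M$ and $N$ once. Then, separately for each $K$, sample all the remaining data conditionally on $M$, $N$ and the event $M'\cap E(K)=m_K$. Keep the resulting circuits inside $K$. Circuits in different parts are disjoint, so together they form a $k$-system for the same $M$ and $N$. Let $X,X'$ be given by Lemma \ref{switch}.

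The pair $(M,N)$ is independent of $M'$. Therefore the data used for $K$ have the original law conditioned on $M'\cap E(K)=m_K$, and so $\EE X=x+u$. By Lemma \ref{switch}, the measurable function
\[
y=(1-\lambda)(x+u)+\lambda\EE X'
\]
is $(Z,\lambda)$-approximate. It is thus within $\varepsilon/2$ of $Q$. Finally, $X$ and $X'$ take values in $[0,1]$ and have vertex sums at most $2$. Hence $\|y-x-u\|_2^2\le\|y-x-u\|_1\le2\lambda\le\varepsilon^2/4$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{shrink}, assume that $s>0$. We treat the bipartite and the non-bipartite components separately.

On the bipartite components we use \cite[Theorem 3.3]{BKS} with $f=c=1$. It states that if $\tau$ is a measurable perfect fractional matching of a bipartite graphing, and $\{0<\tau<1\}$ is hyperfinite and nowhere two-ended, then $\tau$ is an a.e.\ limit of convex combinations of measurable perfect matchings. Here $\{0<\tau<1\}$ is the whole edge set, and Scheff\'e's lemma gives convergence in $L^2$.

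On the non-bipartite components, let $x$ be a continuity point. Lemma \ref{random} and Proposition \ref{key} give independent $M,M'$ with marginals $x$ and $M=M'$ a.s. So $x(1-x)=0$, that is, $x$ is a measurable perfect matching. By Lemma \ref{dense}, these matchings are weakly dense in $Q$. By Mazur's lemma, their convex hull is dense in norm.
\end{proof}

\section{The two-ended case}\label{sec:two}

In this section $G$ is locally finite, hyperfinite and two-ended, and $\tau\in Q$ is everywhere positive. A \emph{cutset} is a finite connected set whose removal splits its component into exactly two components, both infinite. Fix a Borel maximal disjoint family of cutsets. By (F1), this family is ordered like $\ZZ$ in a.e.\ component, up to reversal. The same holds for any Borel subfamily in the components that it meets.

The two tails of a.e.\ line of a Borel subgraph converge to different ends. Otherwise there would be an extreme cutset meeting the line, and this would select a finite subset of the line.

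We need a bipartite counterpart of Proposition \ref{key}. The argument is close to those of \cite[Lemmas 4.2 and 5.5]{BKS}.

\begin{lemma}\label{bip}
If $G$ is bipartite and $x$ is a continuity point, then in a.e.\ component the graph $F=\{0<x<1\}$ is empty or a single line.
\end{lemma}

\begin{proof}
Suppose that $F$ contains cycles in a non-null set of components. Then for some $\delta>0$ there is a non-null Borel family of disjoint cycles of bounded length on which $\delta\le x\le1-\delta$. Adding $\delta$ and $-\delta$ alternately around each cycle, in either of the two ways, keeps us in $Q$. This contradicts Lemma \ref{spread}. So $F$ is acyclic. It has no vertex of degree one, so by (F2) it is a union of lines. Along each line, $x$ alternates between two values.

Suppose that a non-null set of components contain two lines. For some $n\ge2$, a non-null set of components contain both two lines on which $1/n\le x\le1-1/n$ and a cutset of our family on whose edges $\tau\ge1/n$. Keep only these components and these cutsets. Let $b>0$ be the measure of the remaining family of cutsets.

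Given $k$, group the cutsets in a Borel way into blocks $T_1,\dots,T_l$ of consecutive members, with $3k\le l\le6k$. Let $K$ be the finite set of vertices in or between the members of a block. Choose paths $P,P'$ in $K$ from $T_1$ to $T_l$, lying on two different lines as above. Let $a_i,a_i'$ be their first vertices in $T_i$, and join $a_i$ to $a_i'$ by a path inside $T_i$.

For $i\le k$, consider the closed walk that follows $P$ from $a_i$ to $a_{l+1-i}$, crosses to $P'$, follows it back to $a_i'$, and crosses to $a_i$. Fix a proper $2$-coloring of $K$. Let $z_i$ count each step of this walk with sign $+1$ from black to white and $-1$ from white to black. All vertex sums of $z_i$ vanish. Put
\[
u_K=\pm\frac1{kn}\sum_{i\le k}z_i,
\]
with a uniformly random sign.

The steps along $P$ and $P'$ contribute at most $1/n$ in absolute value to each of their edges. The crossing paths are disjoint, and contribute at most $1/(kn)\le\tau(e)/k$ to each of their edges $e$. Thus for every Borel choice of signs, the sum $u$ satisfies
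\[
\frac{k(x+u)+\tau}{k+1}\in Q.
\]
Also $\|u\|_2^2\le2$, since $u_K$ is supported on at most $2|K|$ edges. So $\operatorname{dist}_2(x+u,Q)=O(1/k)$.

On the other hand, $|u_K|=1/n$ on the edge by which $P$ enters $a_i$, for each $k<i\le l-k$. There are at least $l/3$ such edges. After discarding the sets $K$ above some size, we still have $\int_\cK\sum_eu_K(e)^2\ge b/(4n^2)$. This bound does not depend on $k$, so for large $k$ we contradict Lemma \ref{spread}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{parity}]
A perfect matching is an odd subgraph. Conversely, let $J$ be a measurable odd subgraph. By Lemma \ref{shrink}, assume that $s>0$. Theorem \ref{edmonds} handles the finite components, and Theorem \ref{main} handles the one-ended ones. By (F2), we may assume that $G$ is two-ended.

For a perfect matching $M$ of a component, put
\[
p(M)=|(M\triangle J)\cap\partial S|\bmod 2,
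\]
where $S$ is any infinite, co-infinite subset of the component with finite boundary. Any two such sets differ by finitely many vertices, up to complementation. Since $M\triangle J$ has even degrees, $p(M)$ does not depend on $S$. If $M\triangle M'$ is a single line joining the two ends, then $p(M)\ne p(M')$.

On the bipartite components, take a continuity point $x$. By Lemma \ref{bip}, either $x$ is integral on a component, or it can be rounded in two ways, which differ by one line. In the second case choose the rounding with $p=0$.

On the non-bipartite components, take a random perfect matching whose marginals form a continuity point. By Proposition \ref{key}, two independent samples with the same value of $p$ are a.s.\ equal. Condition on the least value of $p$ that has positive probability. The conditional law is a point mass in a.e.\ component, and so defines a measurable perfect matching.
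\end{proof}

\section{Factor of iid perfect matchings}\label{sec:fiid}

All Cayley graphs are taken with respect to finite symmetric generating sets. A factor of iid perfect matching of a Cayley graph of $\Gamma$ is the same as a measurable perfect matching of the corresponding Schreier graphing $G$ of the Bernoulli shift $[0,1]^\Gamma$.

We use two results of Cs\'oka and Lippner \cite[Theorem 1.1 and Section 2]{CL}. First, every Cayley graph of a non-amenable group has a factor of iid perfect matching. Second, consider an infinite connected vertex-transitive graph of degree $d\ge3$. Either it has a perfect matching invariant under all automorphisms, or every finite set of at least two vertices has at least $d+1$ boundary edges.

\begin{proof}[Proof of Theorem \ref{fiid}]
Suppose that $h:\Gamma\to\ZZ$ is onto and its kernel $\Delta$ has odd order. The parity argument of \cite[Lemma 9.1]{BKS} does not need bipartiteness, and we recall it. Given a measurable perfect matching $M$, put
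\[
S_v=\{\gamma v:h(\gamma)\le0\},\qquad f(v)=|M\cap\partial S_v|\bmod2.
\]
The sets $S_{\gamma v}$ and $S_v$ differ by $|h(\gamma)|\,|\Delta|$ vertices. Hence $f(\gamma v)\equiv f(v)+h(\gamma)\pmod 2$. So $f$ is non-constant and invariant under the infinite subgroup $h^{-1}(2\ZZ)$. This is impossible, because that subgroup acts ergodically.

Now suppose that $\Gamma$ is not of this form. We may assume that $\Gamma$ is amenable, so that $G$ is hyperfinite \cite{OW}. We may also assume that the Cayley graph has no invariant perfect matching. Let $d$ be its degree. If $d=2$, it is a line and has no blossoms. If $d\ge3$, every blossom has at least $d+1$ boundary edges. In both cases $\tau=1/d$ satisfies \eqref{blossom} and is strict at infinity. If $\Gamma$ is one-ended, Theorem \ref{main} finishes the proof.

If $\Gamma$ is two-ended, it has a finite normal subgroup $\Delta$ with quotient $\ZZ$ or the infinite dihedral group \cite[Theorem 5.12]{SW}. In the dihedral case some generator maps to a reflection, and so has finite even order. As observed in \cite[Section 9]{BKS}, matching within its orbits gives a measurable perfect matching.

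In the remaining case $\Gamma\cong\ZZ\ltimes\Delta$ with $|\Delta|$ even, so $\Delta$ contains an involution $\delta$. For each unordered pair $\{v,\delta v\}$, choose in a Borel way a shortest path joining its two points. These paths have bounded length, so each edge lies on finitely many of them. Every vertex is an endpoint of exactly one path. The sum of the paths modulo $2$ is therefore a measurable odd subgraph, and Theorem \ref{parity} applies.
\end{proof}

\end{document}
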